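# The minimax risk of every additive functional of a discrete distribution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a universal constant, the minimax risk of estimating $\sum_{i\le k}\phi(p_i)$ from $n$ samples, for every bounded function $\phi$, every $n$ and every $k\ge3$. The risk is the value of an explicit one-dimensional convex approximation problem, and a linear estimator attains it. The result extends to asymmetric functionals and to functionals of several distributions. Linear estimators are also optimal up to a universal constant in every dominated product experiment. Finally, we find the exact leading constants for estimating Shannon entropy and support size.

## 1. Introduction

Draw $n$ independent samples from $P=(p_1,\dots,p_k)$, and let $N_i$ count symbol $i$. Let $R^*$ be the minimax mean squared error for estimating $F(P)=\sum_i\phi(p_i)$. Fukuchi and Sakuma [FS17] asked which property of $\phi$ determines $R^*$. We answer this question with no assumption on $\phi$ other than boundedness.

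### Previous results

**Particular functionals.** Wu and Yang [WY16] and Jiao, Venkat, Han and Weissman [JVHW] proved that, for entropy,
$$R^*\asymp \frac{k^2}{(n\log k)^2}+\frac{\log^2k}{n}\qquad(n\gtrsim k/\log k).$$
Power sums are treated in [JVHW], and Rényi entropy most recently in [AK, W]. For support size, [WY19] determines the sample complexity within an asymptotic factor of about six.

**Smoothness classes.** The papers [FS17, FS18] treat functions whose derivatives behave like those of $p^\alpha$. Hao and Orlitsky [HO] give general upper bounds, which are optimal for the worst Lipschitz functional.

**Duality.** Valiant and Valiant [VV] showed that linear estimators are nearly optimal for symmetric additive functionals that are Lipschitz in relative earthmover distance. Their accuracy must be at least $n^{-o(1)}$ times the Lipschitz constant. For separable functionals in product experiments, Polyanskiy and Wu [PW] proved
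$$\frac{\delta^2}{2400}-\frac{K_V}{2k}\le \frac{R^*}{k^2}\le\delta^2 .$$
Here $\delta$ is a $\chi^2$ modulus of continuity and $K_V$ is the largest prior variance of $\phi$. The subtracted term does not shrink with the noise level, and it cannot be dropped: for noiselessly observed bits, $R^*=0$ while $\delta\asymp k^{-1/2}$.

The obstacle to a general theorem is that the usual lower bound needs two priors under which $F$ concentrates. This has had to be checked case by case.

### Results

We allow $m$ unknown distributions on $[k]$, with $n_l\ge1$ samples from the $l$-th. Let $p_i=(p_i^1,\dots,p_i^m)\in[0,1]^m$ list the probabilities of symbol $i$, and let $N_i$ list its counts. Write $|p|=\sum_lp^l$. The symbols $\mathbb E_p$ and $\operatorname{Var}_p$ refer to $X\sim\bigotimes_l\mathrm{Bin}(n_l,p^l)$.

The target is $F=\sum_i\phi_i(p_i)$. Besides $R^*$, we consider three quantities.

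- $R_{\rm lin}$ is the minimax mean squared error among *linear* estimators, those of the form $\sum_ig_i(N_i)$.
- $\varepsilon^*$ is the infimum of the $\varepsilon$ for which some estimator $T$, possibly randomized, has $\Pr(|T-F|>\varepsilon)\le1/3$ for all distributions.
- $K$ is the infimum of the $\kappa\ge0$ for which there are $a\in\mathbb R^m$, a probability vector $u$, and functions $g_i$ such that, for all $i$ and all $p\in[0,1]^m$,
$$|\phi_i(p)-a\cdot p-\mathbb E_pg_i|\le\kappa\,(u_i+|p|),\qquad \operatorname{Var}_pg_i\le\kappa^2(u_i+|p|).\tag{1}$$

**Theorem 1.** *There is a constant $C_m$, depending only on $m$, such that for all $k\ge3$, all sample sizes and all bounded $\phi_1,\dots,\phi_k$,*
$$C_m^{-1}K^2\le\tfrac13(\varepsilon^*)^2\le R^*\le R_{\rm lin}\le(m+1)(m+3)K^2.$$

If all $\phi_i$ are equal, averaging (1) over $i$ shows that we may take $u_i=1/k$ and a single $g$. Put $(n)_j=n!/(n-j)!$. For $m=1$, the variance formula (10) below then gives the answer to the question of [FS17]:
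$$\boxed{\,R^*\asymp\inf_{\substack{a\in\mathbb R\\ \deg f\le n}}\ \sup_{0\le p\le1}\left[\frac{(\phi(p)-ap-f(p))^2}{(p+1/k)^2}+\frac1{p+1/k}\sum_{j=1}^n\frac{(p(1-p))^jf^{(j)}(p)^2}{j!\,(n)_j}\right].}$$
The infimum is over polynomials $f$, and the implied constants are absolute. The function $\phi$ may be discontinuous and may depend on $n$ and $k$.

Theorem 1 also covers the $\ell_1$ distance to each fixed reference distribution. It covers the total variation, squared Hellinger and Jensen–Shannon divergences between two unknown distributions, with unequal sample sizes.

The optimality of linear estimators is not special to counts.

**Theorem 2.** *Let $X_i\sim P_{i,\theta_i}$, $1\le i\le k$, be independent, where each family $(P_{i,y})_{y\in\Theta_i}$ is dominated. Let $\phi_i:\Theta_i\to\mathbb R$ be arbitrary. Let each $c_i:\Theta_i\to[0,\frac12]$ vanish somewhere, and put $\Omega=\{\theta:\sum_ic_i(\theta_i)\le1\}$. If some estimator of $\sum_i\phi_i(\theta_i)$ has mean squared error at most $r^2>0$ on $\Omega$, then some estimator $\sum_ig_i(X_i)$ has mean squared error at most $(132r)^2$ on $\Omega$.*

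The choice $c_i=0$ gives unconstrained problems. The choice $c_i(y)=\mathbf 1\{y\ne0\}/s$ gives sparsity $s\ge2$.

For entropy and support size we obtain exact constants. Let $E_L(\phi)$ be the error of best uniform approximation of $\phi$ on $[0,1]$ by polynomials of degree at most $L$. By a theorem of Ibragimov (see [JVHW]), the limit
$$c_H=\lim_{L\to\infty}L^2E_L(-p\log p)$$
exists and is positive. Numerically, $c_H\approx0.227$. Logarithms are natural.

**Theorem 3.** *Let $k\to\infty$.*

*(a) If $n\log k/k\to\infty$, the minimax risk for Shannon entropy is*
$$R^*=(1+o(1))\left[\Big(\frac{c_H\,k}{n\log k}\Big)^2+\frac{\log^2k}{4n}\right].$$

*(b) Consider distributions whose nonzero masses are at least $1/k$. Let $n^*$ be the number of samples needed to estimate the support size within $\epsilon k$ with probability $0.9$. If $\epsilon\to0$ and $\epsilon=k^{-o(1)}$, then*
$$n^*=\Big(\frac14+o(1)\Big)\frac{k}{\log k}\log^2\frac1\epsilon.$$

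Part (a) covers the whole range in which entropy can be estimated consistently. In part (b), [WY19] had placed the constant between $1/(2e^2)$ and $1/2.494$. Both constants are attained by the unbiased estimator of a single polynomial of degree $(1-o(1))\sqrt{n\log k}$, with no sample splitting.

**Corollary 4.** *Let $0<\alpha<1$. Suppose $\phi\in C[0,1]\cap C^2(0,1]$ and $|\phi''(p)|\asymp p^{\alpha-2}$ as $p\to0$. For all $k\ge3$ and $n\ge k\log k$,*
$$R^*\asymp_\phi\frac{k^2}{(n\log k)^{2\alpha}}+\frac{k^{2-2\alpha}}n.$$

This confirms the suggestion in [FS17] that two derivatives should suffice. For $\alpha\le1/2$, [FS17, FS18] state the rate $k^2/(n\log n)^{2\alpha}$ once $k$ exceeds a power of $\log n$, and [FS18] leaves smaller $k$ open. Corollary 4 settles that range. It also shows that the stated rate is too small when $\log k=o(\log n)$.

### Method

For Theorems 1 and 2 we construct no indistinguishable priors. Instead we turn an arbitrary estimator $T$ into a linear one. We average its Hájek projections $\mathbb E[T\mid X_i]$ (see [H]) over a prior chosen by the minimax theorem. The variances of the projections sum to at most that of $T$. Their biases are discrete partial derivatives of the bias of $T$, and a bounded function cannot have a large gradient along a whole path. Concentration of $F$ is never needed.

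The use of convex duality follows [VV, PW]. Theorem 3 is proved separately, by refining the polynomial method of [LNS, CL, JVHW, WY16].

## 2. Linearization in product experiments

Write $\theta^{i\to y}$ for $\theta$ with its $i$-th coordinate replaced by $y$. Fix points $o_i$ with $c_i(o_i)=0$, and put
$$c(\theta)=\sum_ic_i(\theta_i),\qquad \nabla_iB(\theta,y)=B(\theta^{i\to y})-B(\theta^{i\to o_i}).$$

**Lemma 5.** *Let the sets $\Theta_i$ be finite. Let $B:\prod_i\Theta_i\to\mathbb C$ and $v_i:\prod_j\Theta_j\to[0,\infty)$ satisfy $|B|\le1$ and $\sum_iv_i\le1$. There are a probability measure $\rho$ on $\{c\le\frac12\}$ and a probability vector $u$ such that, for all $i$ and $y\in\Theta_i$,*
$$\big|\mathbb E_\rho\nabla_iB(\theta,y)\big|+\mathbb E_\rho v_i(\theta^{i\to y})\le44u_i+88c_i(y).$$

*Proof.* Let $B_1,B_2$ be the real and imaginary parts of $B$. Consider the following finite zero-sum game. The minimizer chooses $\theta$ with $c(\theta)\le\frac12$. For each $i$, the maximizer chooses $y_i\in\Theta_i$ and $\sigma_i\in\{\pm1\}^2$. The payoff is
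$$\sum_i\Big[\sum_{l=1}^2\sigma_{il}\nabla_iB_l(\theta,y_i)+v_i(\theta^{i\to y_i})-88c_i(y_i)\Big].$$
It suffices to show that the value is at most $44$. For then an optimal mixed strategy $\rho$ satisfies
$$\sum_i\max_y\big[\,|\mathbb E_\rho\nabla_iB(\theta,y)|+\mathbb E_\rho v_i(\theta^{i\to y})-88c_i(y)\big]\le44,$$
and each maximum is nonnegative, as $y=o_i$ shows.

Fix a mixed strategy of the maximizer, and let $\mu_i$ be the law of $(y_i,\sigma_i)$. Put
$$M=\sum_i\int c_i(y)\,d\mu_i,\qquad \gamma=\frac1{2+4M}.$$
For $t\in[-\frac14,\frac14]^2$, define $\pi_{i,t}$ by
$$\int\varphi\,d\pi_{i,t}=\varphi(o_i)+\gamma\int(1+t\cdot\sigma)\big(\varphi(y)-\varphi(o_i)\big)\,d\mu_i(y,\sigma).$$
This is a probability measure, since $\gamma/2\le\gamma(1+t\cdot\sigma)\le3/4$.

Let $\mathbb E$ denote expectation when $t$ is uniform and, given $t$, $\theta\sim\bigotimes_i\pi_{i,t}$. Then $\mathbb Ec(\theta)=\gamma M\le\frac14$. The cutoff $\chi(\theta)=(1-2c(\theta))_+$ therefore has $\mathbb E\chi\ge\frac12$. The minimizer responds with the law of $\theta$ tilted by $\chi/\mathbb E\chi$.

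The function $t\mapsto\mathbb E[\chi B_l\mid t]$ is bounded by $1$ in absolute value. So the average of its derivative in $t_l$ is at most $4$. By the product rule, this says
$$\gamma\sum_i\int\sigma_l\,\mathbb E\nabla_i(\chi B_l)(\theta,y)\,d\mu_i\le4.$$
Moreover,
$$\begin{aligned}|\nabla_i(\chi B_l)(\theta,y)-\chi(\theta)\nabla_iB_l(\theta,y)|&\le|\chi(\theta^{i\to y})-\chi(\theta)|+|\chi(\theta^{i\to o_i})-\chi(\theta)|\\&\le2c_i(y)+4c_i(\theta_i).\end{aligned}$$
Hence, for $l=1,2$,
$$\sum_i\int\sigma_l\,\mathbb E[\chi(\theta)\nabla_iB_l(\theta,y)]\,d\mu_i\le\frac4\gamma+2M+1=\frac{9}{2\gamma}.$$
Finally, $\pi_{i,t}$ dominates $\gamma/2$ times the law of $y_i$, so
$$\sum_i\int\mathbb E[\chi(\theta)v_i(\theta^{i\to y})]\,d\mu_i\le\frac2\gamma\,\mathbb E\sum_iv_i(\theta)\le\frac2\gamma.$$
The expected payoff is thus at most $22/\gamma-88M=44$. Von Neumann's minimax theorem completes the proof. ∎

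**Proof of Theorem 2.** Rescale so that $r=1$. Let $T$ be the estimator, which we may take to be nonrandomized. On $\Omega$ define
$$B(\theta)=\mathbb E_\theta T-\sum_i\phi_i(\theta_i),\qquad v_i(\theta)=\operatorname{Var}_\theta\mathbb E_\theta[T\mid X_i],$$
and set both to zero elsewhere. Then $|B|\le1$. The centered conditional expectations are orthogonal, so Bessel's inequality gives $\sum_iv_i\le1$.

For $c(\theta)\le\frac12$ put
$$h_{i,\theta}(x)=\mathbb E_\theta\, T(X^{i\to x})-\sum_{j\ne i}\phi_j(\theta_j).$$
This does not depend on $\theta_i$. Since $\theta^{i\to y}\in\Omega$ for every $y$, it belongs to the convex set
$$\mathcal H_i=\{h:\ \mathbb E_y(h-\phi_i(y))^2\le1\text{ for all }y\in\Theta_i\}.$$
Under $P_{i,y}$ it has mean $\phi_i(y)+B(\theta^{i\to y})$ and variance $v_i(\theta^{i\to y})$.

Apply Lemma 5 to finite subsets of the $\Theta_i$ containing the $o_i$. Put $h_i=\mathbb E_\rho h_{i,\theta}$ and $b_i(y)=\mathbb E_yh_i-\phi_i(y)$. Since variance is convex, on these subsets
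$$|b_i(y)-b_i(o_i)|+\operatorname{Var}_yh_i\le44u_i+88c_i(y).\tag{2}$$

We pass to all $y$ by compactness. By the Halmos–Savage theorem, some finite measure
$$\lambda_i=\sum_{s\ge1}2^{-s}(1+\phi_i(y_s)^2)^{-1}P_{i,y_s}$$
dominates the $i$-th family. The set $\mathcal H_i$ is bounded in $L^2(\lambda_i)$. A convergent sequence in it has an almost everywhere convergent subsequence. Fatou's lemma and uniform integrability then show that $\mathcal H_i$ is closed, and that each inequality (2) defines a closed convex set of pairs $(h,u)$. These sets are weakly compact and have the finite intersection property. So one pair $(h,u)$ satisfies (2) for all $i$ and $y$.

Take $g_i=h_i-b_i(o_i)$. On $\Omega$, the absolute bias and the variance of $\sum_ig_i(X_i)$ add up to at most $132$. ∎

## 3. Proof of Theorem 1

### 3.1 The upper bound

**Lemma 6.** *For all functions $g_i$, we have $\operatorname{Var}\sum_ig_i(N_i)\le2\sum_i\operatorname{Var}g_i(N_i)$.*

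*Proof.* List all observations as $Y_1,Y_2,\dots$, and put $\xi_{s,i}=\mathbf 1\{Y_s=i\}-\Pr(Y_s=i)$. Expand
$$g_i(N_i)-\mathbb Eg_i(N_i)=\sum_{S\ne\emptyset}a_{i,S}\prod_{s\in S}\xi_{s,i}.$$
Terms with different $S$ are orthogonal. The covariance matrix $\Gamma_s$ of $(\xi_{s,i})_i$ satisfies $\sum_{j\ne i}|\Gamma_{s,ij}|=\Gamma_{s,ii}$. So the entrywise product of the $\Gamma_s$, $s\in S$, is diagonally dominant. As a quadratic form it is at most twice its diagonal. Sum over $S$. ∎

If (1) holds, the estimator $\sum_la^l+\sum_ig_i(N_i)$ has bias at most $(m+1)\kappa$ and variance at most $2(m+1)\kappa^2$. This proves the last inequality of Theorem 1. Chebyshev's inequality gives $(\varepsilon^*)^2\le3R^*$.

### 3.2 The lower bound

Suppose that $\varepsilon>0$ and that $\Pr(|T-F|>\varepsilon)\le1/3$ for all distributions. We show that $K\le C\varepsilon$. Constants in this section depend only on $m$. By sufficiency, we may take $T$ to be a randomized function of the counts.

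Define
$$d(p,q)=\sum_l\sqrt{n_l}\Big(\big|\sqrt{p^l}-\sqrt{q^l}\big|+\big|\sqrt{1-p^l}-\sqrt{1-q^l}\big|\Big).$$
This distance is additive along line segments. We use the Hellinger bound
$$\mathrm{TV}(P^{\otimes n},Q^{\otimes n})\le\sqrt n\sum_x\big|\sqrt{P(x)}-\sqrt{Q(x)}\big|.$$
In particular, the laws of $X$ under $p$ and $q$ are within $d(p,q)$ in total variation.

With $\hat p=(X^l/n_l)_l$, we have
$$\mathbb E_p\,d(\hat p,p)^2\le C,\qquad\mathbb E_p\big[|\hat p|\,d(\hat p,p)^2\big]\le C|p|.\tag{3}$$
For $m=1$ these follow from $\max(x,y)(\sqrt x-\sqrt y)^2\le(x-y)^2$ and $\operatorname{Var}\hat p=p(1-p)/n$. Independence gives the general case.

**Step 1: a crude modulus of continuity.** We find $a\in\mathbb R^m$ such that every $\psi_i(p)=\phi_i(p)-a\cdot p$ satisfies
$$|\psi_i(p)-\psi_i(q)|\le C_0\varepsilon\,(1+d(p,q)).\tag{4}$$

Fix $l$, write $n=n_l$, and let $\mathbf e$ be the $l$-th unit vector. Put
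$$D_i(p,t)=\phi_i(p+t\mathbf e)-\phi_i(p),\qquad\delta(x,t)=\sqrt n\,(\sqrt{x+t}-\sqrt x).$$
For $i\ne j$ and $z,t\ge0$ with $p^l+z+t\le1$, we claim that
$$|D_i(p,t)-D_j(z\mathbf e,t)|\le C\varepsilon\,\big(1+\delta(p^l,t)+\delta(z,t)\big).\tag{5}$$
Consider the path $p_i=p+s\mathbf e$, $p_j=(z+t-s)\mathbf e$, $0\le s\le t$, with a third symbol carrying all remaining mass. The left side of (5) is the absolute change in $F$ along this path. Cut the path into at most $1+4\delta(p^l,t)+4\delta(z,t)$ pieces, such that the sample laws at the ends of each piece are within $1/4$ in total variation. Across one piece $F$ changes by at most $2\varepsilon$, since otherwise $T$ would witness total variation at least $1/3$. This proves (5).

Let $t_0=1/(8\sqrt n)$ and $A(t)=D_1(\mathbf e/4,t)$. One or two applications of (5) give
$$|D_j(z\mathbf e,t)-A(t)|\le C\varepsilon\qquad\text{for all } j,\ z\in[\tfrac14,\tfrac38],\ t\le t_0.$$
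In particular, $|A(s+t)-A(s)-A(t)|\le C\varepsilon$ for $s,t\le t_0$.

We now use Hyers' doubling argument for approximately additive functions. Put $a^l=A(t_0)/t_0$ and $\tilde A(t)=A(t)-a^lt$. Let $S=\sup_{[0,t_0]}|\tilde A|$, which is finite because $\phi_1$ is bounded. Since $\tilde A(t_0)=0$, we have $|\tilde A|\le S+C\varepsilon$ on $[0,2t_0]$. Also $2|\tilde A(t)|\le|\tilde A(2t)|+C\varepsilon$ for $t\le t_0$. Hence $2S\le S+2C\varepsilon$, so $S\le2C\varepsilon$.

Let $t\le t_0$. If $p^l+t\le\frac34$, then (5) with $z=\frac14$ gives
$$|D_i(p,t)-a^lt|\le C\varepsilon(1+\delta(p^l,t)).$$
Otherwise use (5) with $z=1-p^l-t$, and apply the bound just proved to $D_j(z\mathbf e,t)$. In both cases
$$|D_i(p,t)-a^lt|\le C\varepsilon\,(1+d(p,p+t\mathbf e)).$$
For $t>t_0$, split the increment into $\lceil t/t_0\rceil\le1+16\,d(p,p+t\mathbf e)$ steps to get the same bound. Changing one coordinate at a time proves (4).

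**Step 2: passing to a product experiment.** By (3) and (4), the plug-in estimator of $\psi_k(p_k)$ has mean squared error at most $C\varepsilon^2$. So $T'=T-\sum_la^l-\psi_k(\hat p_k)$ satisfies
$$\Pr\Big(\Big|T'-\sum_{i<k}\psi_i(p_i)\Big|\le C_1\varepsilon\Big)\ge\frac{19}{30}.$$
Rescale $T$ and the $\phi_i$ so that $\varepsilon=\min\{1/C_0,\,1/(2C_1)\}$. We must now show that $K\le C$.

Let $\mathbf i=\sqrt{-1}$ and $\zeta_i=e^{\mathbf i\psi_i}$. Let $U$ be the average of $e^{\mathbf iT'}$ over the internal randomness of $T$. It is a function of $(N_i)_{i<k}$, which we extend by zero to impossible counts.

By [BH], $\mathrm{TV}(\mathrm{Bin}(n,s),\mathrm{Poi}(ns))\le s$. Apply this to the total count of the first $k-1$ symbols in each sample. Given these totals, the multinomial and Poisson models agree. Thus the law of $(N_i)_{i<k}$ is within $\sum_{i<k}|p_i|$ of the law of independent $\mathrm{Poi}(n_lp_i^l)$ counts.

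In that Poisson model, with $\theta=(p_i)_{i<k}$, define
$$B(\theta)=\mathbb E_\theta U\cdot\prod_{i<k}\overline{\zeta_i(p_i)},\qquad v_i(\theta)=\operatorname{Var}_\theta\mathbb E_\theta[U\mid N_i].$$
Since $|U|\le1$, we have $|B|\le1$ and $\sum_iv_i\le1$. When $\sum_{i<k}|p_i|\le1/30$,
$$\operatorname{Re}B\ge\frac{19}{30}\cos\frac12-\frac{11}{30}-\frac2{30}\ge\frac1{10}.\tag{6}$$

**Step 3: linearizing.** We construct a probability vector $u$ and functions $h_i$ with $|h_i|\le10$ such that, for all $i$ and $p$,
$$|\mathbb E_ph_i-\zeta_i(p)|+\mathbb E_p|h_i-\zeta_i(p)|^2\le C(u_i+|p|).\tag{7}$$

Apply Lemma 5 to the first $k-1$ coordinates, with $c_i(p)=30|p|$ and $o_i=0$. For each $\Theta_i$ take a finite subset of $\{|p|\le1/60\}$ containing $0$. Put
$$\beta_i(p)=\mathbb E_\rho B(\theta^{i\to p}),\qquad h_i(x)=\frac1{\beta_i(0)}\,\mathbb E_\rho\Big[\mathbb E_\theta U(N^{i\to x})\prod_{j\ne i,\ j<k}\overline{\zeta_j(p_j)}\Big].$$
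By (6), $|\beta_i(0)|\ge1/10$, so $|h_i|\le10$.

Under Poisson sampling at $p$, the mean of $h_i$ is $\zeta_i(p)\beta_i(p)/\beta_i(0)$. Its variance is at most $100\,\mathbb E_\rho v_i(\theta^{i\to p})$. So Lemma 5 gives the Poisson version of (7) on $\Theta_i$. Since $h_i$ is bounded, returning to binomial sampling costs at most $C|p|$.

The pairs $(h,u)$ now range over a compact finite-dimensional set. Hence one pair satisfies (7) for all $i<k$ and all $|p|\le1/60$. For $|p|>1/60$, (7) follows from boundedness. To include $i=k$, halve $u$ and put $u_k=\frac12$ and $h_k=1$.

**Step 4: taking the logarithm.** Fix $i$ and drop it from the notation. Write $w(p)=u_i+|p|$.

First we improve (4). Suppose $d(p,q)\le\frac12$. The laws of $X$ under $p$ and $q$ then share mass at least $\frac12$, so (7) gives
$$|\zeta(p)-\zeta(q)|^2\le C(w(p)+w(q)).$$
By (4), $|\psi(p)-\psi(q)|\le\frac32<\pi$, so the same bound holds for $|\psi(p)-\psi(q)|^2$. The function $w$ is affine, so chaining along a segment gives, for all $p$ and $q$,
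$$|\psi(p)-\psi(q)|^2\le C\,(1+d(p,q)^2)\,(w(p)+w(q)).$$
With (3), this yields
$$\mathbb E_p(\psi(\hat p)-\psi(p))^2\le Cw(p).\tag{8}$$

Define $g(X)$ to be an argument of the complex number $h(X)$ nearest to $\psi(\hat p)$. Every real number counts as an argument of $0$. For the analysis, let $g_p(X)$ be an argument of $h(X)$ nearest to $\psi(p)$. Then
$$|g_p-\psi(p)|\le\pi|h-\zeta(p)|,\qquad|g-\psi(\hat p)|\le|g_p-\psi(\hat p)|.$$
So the error $Z=g-\psi(p)$ satisfies $|Z|\le\pi|h-\zeta(p)|+2|\psi(\hat p)-\psi(p)|$. By (7) and (8),
$$\operatorname{Var}_pg\le\mathbb E_pZ^2\le Cw(p).\tag{9}$$

For the bias, note that $\operatorname{Im}\big(h\overline{\zeta(p)}\big)=|h|\sin Z$. By (7), its mean is at most $Cw(p)$ in absolute value. Also
$$\big|Z-|h|\sin Z\big|\le Z^2+|Z|\,|h-\zeta(p)|.$$
By (7) and (9), it follows that $|\mathbb E_pZ|\le Cw(p)$. Thus (1) holds with $\kappa=C$, and Theorem 1 is proved. ∎

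## 4. Polynomial estimators

From now on $m=1$, and $\|\cdot\|$ is the supremum norm on $[0,1]$. Write $z(\vartheta,\tau)=\frac12(1-\cos(\vartheta+\mathbf i\tau))$. We use five classical facts; see [A, T].

- **Bernstein.** If $\deg f\le L$, then $|f(z(\vartheta,\tau))|\le e^{L|\tau|}\|f\|$.
- **Markov.** If $\deg f\le L$, then $\|f'\|\le2L^2\|f\|$.
- **Akhiezer.** If $f$ is entire and real on $[0,1]$, then $E_L(f)\le\frac8\pi e^{-L\tau}\max_\vartheta|f(z(\vartheta,\tau))|$ for every $\tau>0$.
- **Jackson.** If $\Phi(\vartheta)=\phi(\sin^2\vartheta)$ is $C^j$, then $E_L(\phi)\le C_jL^{-j}\omega_2(\Phi^{(j)},1/L)$, where $\omega_2$ is the second modulus of smoothness.
- **Duality.** For continuous $\phi$, some signed measure $\nu$ of total variation at most $1$ annihilates all polynomials of degree at most $L$ and has $\int\phi\,d\nu=E_L(\phi)$.

Jackson's theorem with $j=3$ gives $E_L(p^2\log p)=O(L^{-4})$, because $\vartheta\log|\vartheta|$ has second modulus $O(t)$.

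Every polynomial $f$ of degree at most $n$ has a unique unbiased estimator $\hat f(X)$ based on $X\sim\mathrm{Bin}(n,p)$. Its variance is
$$\operatorname{Var}_p\hat f=\sum_{j=1}^n\frac{(p(1-p))^jf^{(j)}(p)^2}{j!\,(n)_j}.\tag{10}$$
To see this, expand $\hat f=\sum_Sa_{|S|}\prod_{s\in S}\xi_s$ in the Bernoulli variables standardized at $p$. Taking the mean at $q$ gives
$$f(q)=\sum_j\binom nja_j\frac{(q-p)^j}{(p(1-p))^{j/2}}.$$
This identifies the $a_j$, and the variance is $\sum_{j\ge1}\binom nja_j^2$.

The next lemma needs the exact exponent and no prefactor depending on $n$. A related coefficient bound appears in [VKVK]. Write $\mathcal B\phi(p)=\mathbb E_p\phi(X/n)$ for the Bernstein operator.

**Lemma 7.** *Let $\deg f\le L<n$ and $y=L^2/(n-L)$. Then*
$$\operatorname{Var}_p\hat f\le e^2ye^y\|f\|^2.$$
*If $f$ is the best approximation to a continuous $\phi$, the estimator $\sum_i\hat f(N_i)$ has bias at most $kE_L(\phi)$. Its standard deviation is at most*
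$$\operatorname{sd}\Big(\sum_i\phi(N_i/n)\Big)+C\sqrt{k(1+y)e^y}\,\big(E_L(\phi)+\|\phi-\mathcal B\phi\|\big).$$

*Proof.* Let $p=z(\vartheta_0,0)\in(0,1)$ and $z=z(\vartheta,\tau)$. Then
$$4|z-p|^2=(\cos\vartheta-\cosh\tau\cos\vartheta_0)^2+\sinh^2\tau\,\sin^2\vartheta_0\ge4\tau^2p(1-p).$$
By Bernstein's bound, $|f(z)|\le\|f\|\exp\big(L|z-p|/\sqrt{p(1-p)}\big)$ for all complex $z$. Cauchy's estimate with radius $j\sqrt{p(1-p)}/L$ gives
$$(p(1-p))^{j/2}|f^{(j)}(p)|\le j!\,(eL/j)^j\|f\|\le e\sqrt j\,L^j\|f\|.$$
Insert this in (10), and use $(n)_j\ge(n-L)^j$ for $j\le L$. This proves the first claim.

The bias bound is immediate. The operator $\mathcal B$ does not increase degree. So $\hat f(X)-f(X/n)$ is the unbiased estimator of the polynomial $f-\mathcal Bf$, which has degree at most $L$ and norm at most $2E_L(\phi)+\|\phi-\mathcal B\phi\|$. Also $|f(X/n)-\phi(X/n)|\le E_L(\phi)$. Now apply the first claim and Lemma 6. ∎

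## 5. Proof of Theorem 3

Put $\ell=\sqrt{n\log k}$. In part (b), take $n=\lfloor\beta k\log^2(1/\epsilon)/\log k\rfloor$ for a fixed $\beta>0$. Then $n=o(k\log k)$ and $\ell/\sqrt k\sim\sqrt\beta\log(1/\epsilon)$.

In both parts, $k=o(\ell^2)$ and $\ell=o(n)$. Fix a small $\eta>0$. We let $k\to\infty$ first and $\eta\to0$ afterwards.

Let $T_L$ be the Chebyshev polynomial, and put $A_L=T_L\big(\frac{k+1}{k-1}\big)$. For $L\asymp\ell$,
$$\log A_L=(2+o(1))L/\sqrt k.\tag{11}$$

### 5.1 Upper bounds

Take $L=\lfloor(1-\eta)\ell\rfloor$. In Lemma 7 we then have $(1+y)e^y\le k^{1-\eta}$ for large $k$.

**Entropy.** Let $\phi(p)=-p\log p$, and discard symbols of zero mass. Write
$$\sum_i\phi(\hat p_i)=\sum_i\hat p_i\log\frac1{p_i}-\sum_iD_i,\qquad D_i=\hat p_i\log\frac{\hat p_i}{p_i}-\hat p_i+p_i.$$
We have $0\le D_i\le(\hat p_i-p_i)^2/p_i$. This gives $\|\phi-\mathcal B\phi\|\le1/n$, and $\mathbb ED_i^2\le C/n^2$ when $np_i\ge1$. When $np_i<1$, the same second moment bound follows from
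$$nD_i\le N_i^2+N_i\log\frac1{np_i}+1.$$

For $Y\sim P$, the variable $Z=\log(1/p_Y)$ is nonnegative and satisfies $\Pr(Z>\log k+t)\le e^{-t}$. Splitting it at $\log k$ gives $\operatorname{sd}Z\le\frac12\log k+\sqrt2$.

By Lemmas 6 and 7, the risk is at most
$$(kE_L(\phi))^2+\Big(\frac{\frac12\log k+\sqrt2}{\sqrt n}+\frac{Ck^{1-\eta/2}}n\Big)^2.$$
Here $E_L(\phi)\sim c_H/((1-\eta)\ell)^2$ and $k^{1-\eta/2}/n=o(k/\ell^2)$. This proves the upper bound in (a).

**Support size.** Put
$$f(p)=1-A_L^{-1}\,T_L\Big(\frac{k+1-2kp}{k-1}\Big).$$
Then $\hat f(0)=f(0)=0$, $\|f\|\le2$, and $|f-1|\le1/A_L$ on $[1/k,1]$. At most $k$ symbols have positive mass. So $\sum_i\hat f(N_i)$ has bias at most $k/A_L$ and variance $O(k^{2-\eta})=o(\epsilon^2k^2)$. If $\beta>1/4$ and $\eta$ is small, (11) gives $1/A_L=o(\epsilon)$. Chebyshev's inequality proves the upper bound in (b).

### 5.2 Indistinguishable priors

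Now put
$$L=\lceil(1+3\eta)\ell\rceil,\quad n'=(1+\eta)n,\quad s=\lceil20/\eta\rceil,\quad J=\lfloor\eta\ell/s\rfloor.$$
We localize near zero with the polynomial $q$ defined by
$$q(\sin^2\vartheta)=\Big(\frac{\sin J\vartheta}{J\sin\vartheta}\Big)^{2s}.$$
It satisfies $\deg q\le\eta\ell$, $q(0)=1$ and $0\le q(p)\le\min\{1,(J^2p)^{-s}\}$ on $[0,1]$. Let $b=0$ in part (a) and $b=1/k$ in part (b).

**Lemma 8.** *Let $\nu$ be a signed measure on $\{0\}\cup[b,1]$, of total variation at most $1$, that annihilates polynomials of degree at most $L$. There are probability measures $\pi_\pm$ on the same set with the following properties.*

1. *$\pi_+-\pi_-=2(1-\gamma)\,q\nu$, where $\gamma\to0$.*
2. *The measures $\pi_\pm$ have the same mean, which is $o(1/k)$. If $b=0$, their second moments are $O(\ell^{-4})$.*
3. *The mixtures $M_\pm=\int\mathrm{Poi}(n'p)\,d\pi_\pm(p)$ satisfy $\mathrm{TV}(M_+^{\otimes k},M_-^{\otimes k})\to0$.*

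*Proof.* Let $\gamma=k^{-\eta/2}$ and $\Lambda=\lceil k^{\eta/10}\rceil$. Let $\omega$ be the law of $\max(x/n',b)$, for $x$ uniform on $\{0,\dots,\Lambda\}$. The positive and negative parts $(q\nu)_\pm$ have a common mass $\mu\le\frac12$. Set
$$\pi_\pm=(1-\gamma)\big[2(q\nu)_\pm+(1-2\mu)\delta_0\big]+\gamma\omega.$$
Property 1 is immediate. The means agree because $q\nu$ annihilates $p$. The moment bounds follow from $pq(p)\le J^{-2}$, $p^2q(p)\le J^{-4}$ and $\gamma\Lambda^2=o(\log^{-2}k)$.

For property 3, take any signs $\sigma_x$, and put $f(z)=\sum_x\sigma_xe^{-n'z}(n'z)^x/x!$. At $z=z(\vartheta,\tau)$ we have $|z|+|1-z|=\cosh\tau$, so
$$|f(z)|\le e^{n'(|z|-\operatorname{Re}z)}\le e^{n'(\cosh\tau-1)}.$$
The measure $q\nu$ annihilates polynomials up to degree $L-\deg q\ge(1+2\eta)\ell$. Apply Akhiezer's bound with $\tau=(1+2\eta)\ell/n'$, which tends to $0$. For large $k$ this gives
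$$\sum_x|M_+(x)-M_-(x)|\le C\exp\Big(-(1-o(1))\frac{(1+2\eta)^2}{2(1+\eta)}\log k\Big)\le k^{-1/2-\eta}.$$

Next, $M_\pm(x)\ge k^{-\eta}$ for $x\le\Lambda$ and large $k$, because of the component $\gamma\omega$. Indeed, if $x\ge n'b$, the law $\mathrm{Poi}(x)$ gives $x$ mass at least $c\Lambda^{-1/2}$. If $x<n'b$, the law $\mathrm{Poi}(n'b)$ gives it mass at least $e^{-n'b}=k^{-o(1)}$.

Finally,
$$\sum_{x>\Lambda}|M_+(x)-M_-(x)|\le2\sup_pq(p)\Pr(\mathrm{Poi}(n'p)>\Lambda)=O(k^{-2}).$$
For $n'p\le\Lambda/2$ this follows from a Chernoff bound. For larger $p$ we have $q(p)\le\Lambda^{-s}\le k^{-2}$, since $J^2/n\to\infty$.

Together these estimates give
$$\sum_x\Big(\sqrt{M_+(x)}-\sqrt{M_-(x)}\Big)^2\le k^\eta k^{-1-2\eta}+O(k^{-2})=o(1/k).$$
Squared Hellinger distance is subadditive over products, so property 3 follows. ∎

### 5.3 Lower bound for support size

Lagrange interpolation at the $L+1$ Chebyshev extreme points $x_j$ of $[1/k,1]$ gives $f(0)=\sum_j\lambda_jf(x_j)$ whenever $\deg f\le L$. The $\lambda_j$ alternate in sign, so $\sum_j|\lambda_j|=A_L$. Apply Lemma 8 to
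$$\nu=\frac{\sum_j\lambda_j\delta_{x_j}-\delta_0}{1+A_L}.$$

Give $k$ symbols independent weights $w_i\sim\pi_\pm$, and give one further symbol the weight $1-\eta/2$. Observe independent $\mathrm{Poi}(n'w_i)$ counts. With probability $1-o(1)$, the total weight $W$ lies in $[1-\eta/2,1]$. Then $P=w/W$ is an allowed distribution. With probability $1-o(1)$ the counts also supply at least $n$ samples from it.

Under each prior, the support size has standard deviation at most $\sqrt k=o(\epsilon k)$. Since $q(0)=1$, its two means differ by $2(1-\gamma)k/(1+A_L)$. If $\beta<1/4$ and $\eta$ is small, (11) shows that this gap divided by $\epsilon k$ tends to infinity.

A successful estimator would therefore distinguish the two priors with error probabilities at most $0.1+o(1)$. This contradicts Lemma 8 and proves (b).

### 5.4 Lower bound for entropy

Let $\phi(p)=-p\log p$, and let $\mathcal R$ be the bracket in Theorem 3(a). Choose $\nu$ by duality, so that $\int\phi\,d\nu=E_L(\phi)$.

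Write $1-q(p)=p\,\tilde q(p)$. Markov's inequality gives $\|\tilde q\|\le2\eta^2\ell^2$. Hence
$$\Big|\int\phi\,(1-q)\,d\nu\Big|\le\|\tilde q\|\,E_{L-\deg q}(p^2\log p)\le C\eta^2\ell^{-2},$$
with $C$ absolute. Therefore
$$\int\phi\,q\,d\nu\ge(c_H-O(\eta)-o(1))\,\ell^{-2}.\tag{12}$$

Let $k_0=\lfloor k/\log k\rfloor$. We draw two independent blocks of weights $w_i$ and observe independent $\mathrm{Poi}(n'w_i)$ counts. By independence, the Bayes risk for $G=\sum_i\phi(w_i)$ is the sum of the Bayes risks of the two blocks.

*First block.* If $n>k^2$, the first term of $\mathcal R$ is negligible, and we omit this block. Otherwise draw a uniform sign, and then $k-k_0-1$ independent weights from the corresponding $\pi_\pm$.

Since $\phi(p)\le p\log n+1/n$, Lemma 8 gives $\int\phi^2d\pi_\pm=O(n^{-2})$. So, given the sign, this block's part of $G$ has standard deviation $O(\sqrt k/n)=o(k/\ell^2)$. The two signs are asymptotically indistinguishable. Thus the Bayes risk is at least $1-o(1)$ times the square of half the gap between the conditional means. By (12), it is at least
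$$(c_H-O(\eta)-o(1))^2k^2/\ell^4.$$

*Second block.* Give $k_0$ symbols the weight $t/k_0$ each, and one symbol the weight $1-t$. Here $t$ has the cosine-squared density on $[\frac12-n^{-1/4},\frac12+n^{-1/4}]$, whose Fisher information is $\pi^2\sqrt n$.

This block's part of $G$ is $t\log k_0+\phi(t)+\phi(1-t)$. Its derivative has prior mean $\log k_0$. The counts have Fisher information $n'/(t(1-t))$. By the van Trees inequality [GL], the Bayes risk is at least
$$\frac{\log^2k_0}{\mathbb E[n'/(t(1-t))]+\pi^2\sqrt n}=(1-o(1))\frac{\log^2k}{4n'}.$$

So every estimator of $G$ has Bayes risk at least $(1-O(\eta)-o(1))\mathcal R$.

*Returning to the simplex.* The total weight satisfies $1\le W\le k$. By Lemma 8, its mean is $\bar W=1+o(1)$ and its variance is $O(k\ell^{-4})$. With $P=w/W$, we have
$$G=WH(P)-W\log W.$$

Let $\hat H\in[0,\log k]$ be an entropy estimator with worst-case risk $R$. Order the Poisson observations at random, and apply $\hat H$ to the first $n$. If there are fewer than $n$, which has probability at most $e^{-c\eta^2n}$, use $\hat H=0$. Then $\bar W\hat H-\bar W\log\bar W$ estimates $G$ with root mean squared error at most
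$$\bar W\big(\sqrt R+e^{-c\eta^2n/2}\log k\big)+C\log k\,\operatorname{sd}(W)=(1+o(1))\sqrt R+o(\sqrt{\mathcal R}).$$
Hence $R\ge(1-O(\eta)-o(1))\mathcal R$. This proves (a). ∎

## 6. Proof of Corollary 4

Constants here may depend on $\phi$. The hypothesis gives $|\phi''(p)|\le Cp^{\alpha-2}$ and $|\phi'(p)|\le Cp^{\alpha-1}$ on $(0,1]$. Since $\phi''$ has constant sign near zero, for all small $h$
$$|\phi(h)-2\phi(2h)+\phi(3h)|\ge ch^\alpha.\tag{13}$$

Let $E_L(\phi;\Delta)$ be the best approximation error on $[0,\Delta]$. We need the following uniform form of an estimate in [FS17]:
$$E_L(\phi;\Delta)\asymp(\Delta/L^2)^\alpha\qquad(L\ge1,\ 0<\Delta\le1).\tag{14}$$

The function $\phi(\Delta\sin^2\vartheta)-\phi(0)$ is $O(\Delta^\alpha|\sin\vartheta|^{2\alpha})$, and its second derivative is $O(\Delta^\alpha|\sin\vartheta|^{2\alpha-2})$. So its second modulus is $O(\Delta^\alpha t^{2\alpha})$. Jackson's theorem gives the upper bound in (14).

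For the lower bound, let $f_L$ be the best approximation on $[0,\Delta]$. Apply Markov's inequality twice to the differences of best approximations of dyadically growing degrees, and sum. This gives $|f_L''|\le C(\Delta/L^2)^{\alpha-2}$ on $[0,\Delta]$. Now (13) with $h=\eta\Delta/L^2$ yields
$$4E_L(\phi;\Delta)\ge(c\eta^\alpha-C\eta^2)(\Delta/L^2)^\alpha.$$
A small fixed $\eta$ proves (14).

**Lower bound on $R^*$.** Suppose (1) holds with $u_i=1/k$ and a single $g$. Put $f(p)=\mathbb E_pg$, $\Delta=\log k/(100n)\le1/k$ and $L=\lceil\log k\rceil$. By (10) and Cauchy–Schwarz, the degree-$L$ Taylor polynomial of $f$ at $\Delta$ approximates $f$ on $[0,\Delta]$ within
$$\Big(\operatorname{Var}_\Delta g\cdot\sum_{j>L}\frac{(2n\Delta)^j}{j!}\Big)^{1/2}\le\frac{C\kappa}k.$$
Thus $E_L(\phi;\Delta)\le C\kappa/k$, and (14) gives $\kappa\gtrsim k/(n\log k)^\alpha$.

Next take $h=c'/k$, with $c'$ a small constant. The first term of (10) gives $|f'|\le C\kappa\sqrt n$ on $[h,3h]$. By (13), $k^{-\alpha}\lesssim\kappa/k+\kappa\sqrt n/k$. So $\kappa\gtrsim k^{1-\alpha}/\sqrt n$. Theorem 1 now gives the lower bound.

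**Upper bound on $R^*$.** The derivative bounds imply, for $x\in[0,1]$ and $p\in(0,1]$,
$$|\phi(x)-\phi(p)|\le C\min\{|x-p|^\alpha,\ p^{\alpha-1}|x-p|\},$$
$$|\phi(x)-\phi(p)-\phi'(p)(x-p)|\le Cp^{\alpha-2}(x-p)^2.$$
The second follows from Taylor's theorem when $x\ge p/2$, and from the first otherwise.

Treating $p\le1/n$ and $p>1/n$ separately, we get $\|\phi-\mathcal B\phi\|\le Cn^{-\alpha}$. In these two cases, $\operatorname{Var}_p\phi(X/n)$ is at most $Cn^{-2\alpha}$ and $Cp^{2\alpha-1}/n$ respectively. By Lemma 6, the plug-in estimator has variance $O(kn^{-2\alpha}+k^{2-2\alpha}/n)$.

Apply Lemma 7 with $L=\lceil\frac13\sqrt{n\log k}\rceil$. Then $L\le n/2$ and $(1+y)e^y\le C\sqrt k$. By (14), the risk is
$$O\Big(\frac{k^2}{(n\log k)^{2\alpha}}+\frac{k^{3/2}}{n^{2\alpha}}+\frac{k^{2-2\alpha}}n\Big).$$
The middle term is dominated by the first. ∎
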